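\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\DS}{\DD\langle\cS\rangle}
\DeclareMathOperator{\Ho}{\mathsf{Ho}}
\DeclareMathOperator{\Cat}{\mathsf{Cat}}
\DeclareMathOperator{\Hom}{\mathsf{hom}}
\DeclareMathOperator{\Map}{Map}
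\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Hocolim}{Hocolim}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Lim}[1]{\operatorname{lim}^{#1}}

\begin{document}

\title{Stable derivators with and without models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Groth, the values of a strong stable derivator are triangulated categories. We determine when such a derivator comes from a stable $\infty$-category. On finite diagram shapes it does whenever its underlying category has size at most $\aleph_2$. This bound is optimal: there is an example of size $\aleph_3$ whose underlying triangulated category has no enhancement. On all small shapes, and with the coproduct axiom for small families, it does whenever the underlying category is well generated. Without this hypothesis, the existence of models for all locally small derivators is equivalent to the vanishing of $\Lim{4}$ on towers indexed by the small ordinals. In the constructible universe this holds precisely for weakly compact Grothendieck universes.
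\end{abstract}

\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction and plan}

Stable derivators and stable $\infty$-categories are two ways of enhancing triangulated categories. A stable $\infty$-category $\cC$ gives rise to the derivator $\DD_\cC\colon J\mapsto\Ho(\cC^J)$, defined on finite shapes in general and on all small shapes if $\cC$ is bicomplete. Let us call $\cC$ a \emph{model} of any derivator equivalent to $\DD_\cC$. The main theorem of Groth \cite[Theorem 4.16]{groth}, which builds on work of Franke and Maltsiniotis, recovers one consequence of having a model from the axioms alone: the values of a strong stable derivator are triangulated. Further consequences have since been recovered one at a time, among them higher triangulations by Groth and \v{S}\v{t}ov\'{\i}\v{c}ek \cite{GS} and filtered enhancements by Modoi \cite{modoi}. The strongest statement of this kind would be that every strong stable derivator has a model. In this paper we determine how much of that statement is true.

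Consider first a strong stable derivator $\DD$ on finite posets or on finite direct categories. We prove that \emph{$\DD$ has a model if a skeleton of $\DD(e)$ has at most $\aleph_2$ morphisms} (Theorem~\ref{thm_finite}). It follows, with no restriction on size, that every equivalence-invariant first-order property of the derivators $\DD_\cC$ is a consequence of the axioms (Corollary~\ref{cor_transfer}). The bound is sharp: \emph{there is an example of size $\aleph_3$ such that the triangulated category $\DD(e)$ does not embed in the homotopy category of any stable $\infty$-category}. The same construction gives a derivator on all small categories which satisfies the axioms of \cite{groth} verbatim and has no model (Corollary~\ref{cor_sharp}).

The axiom (Der1) of \cite{groth} concerns finite disjoint unions. For derivators on all small categories it is now customary to impose it for small disjoint unions. Under this assumption we show that the diagrams with values in any essentially small triangulated subcategory have a model, and that \emph{$\DD$ has a presentable model if and only if $\DD(e)$ is well generated} (Theorem~\ref{thm_small}). This characterizes intrinsically the stable derivators of small presentation in the sense of Renaudin \cite{renaudin}. Finally, let $\kappa$ be the inaccessible cardinal which separates small from large. Then \emph{all locally small derivators of this kind have models if and only if $\Lim4$ vanishes on all $\kappa$-indexed towers of small abelian groups} (Theorem~\ref{thm_large}). This is the case if $\kappa$ is weakly compact, and under $V=L$ it is the case only then.

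The closest earlier results are the representability theorems of Arlin \cite{arlin_thesis} and Kaledin \cite{kaledin,kaledin_overview}. They give conditions under which a prederivator with small values, or a variant of one, comes from an $\infty$-category. The first part of Theorem~\ref{thm_small} is of the same nature; its point is that no conditions beyond the usual axioms are needed. These theorems use infinite shapes, and Kaledin remarks in \cite{kaledin_overview} that a restriction to finite posets does not seem possible in his theory. All such arguments, ours included, descend from those of Brown \cite{brown} and Adams \cite{adams}. That representability on finite objects depends on cardinality was shown for cohomological functors by Christensen, Keller, and Neeman \cite{CKN}. Triangulated categories without enhancements were found by Muro, Schwede, and Strickland \cite{MSS} and by Rizzardo and Van den Bergh \cite{RVdB}. We know of no earlier example which underlies a strong stable derivator.

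The paper is organized as follows. In Section~\ref{sec_gluing} we use the triangulations to glue coherent diagrams along sieves, and we prove the amalgamation result responsible for the bound $\aleph_2$. In Section~\ref{sec_cof} we associate a cofibration category to a coherent diagram on a poset and show that it provides a model once the diagram is sufficiently rich. Such diagrams are constructed in Section~\ref{sec_existence}. Section~\ref{sec_without} contains the counterexamples and the criterion in terms of $\Lim4$.

Two remarks on terminology are needed. As in \cite{groth}, \emph{stable} derivators are from now on assumed to be strong. Strongness is necessary for having a model and does not follow from the other axioms \cite{lagkas}. Secondly, \emph{small} means of cardinality less than a fixed uncountable inaccessible cardinal $\kappa$, and large objects are handled in a larger universe.

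\section{Gluing along sieves}\label{sec_gluing}

\subsection{Basic facts}

A derivator is \emph{of finite type} if it is defined on the finite posets or on the finite direct categories (the finite skeletal categories without non-identity endomorphisms). Every derivator on $\Cat$ restricts to one of finite type. We call a derivator on $\Cat$ \emph{big} if $\DD(\coprod J_i)\to\prod\DD(J_i)$ is an equivalence for every small family $(J_i)$. In that case all $\DD(J)$ have small coproducts, these are preserved by the functors $u^\ast$ and $u_!$, and the homotopy colimit over a disjoint union is the coproduct of the homotopy colimits.

We freely use the following results of \cite{groth}. Restriction along a right adjoint does not change homotopy colimits. Homotopy left Kan extension along a Grothendieck opfibration commutes with pullback, and along a cosieve it is extension by zero. CoCartesian squares can be composed and cancelled, and in $\DD^K$ they are detected pointwise. If one arrow of a square is invertible, then the square is coCartesian if and only if the parallel arrow is invertible. Finally, the values of a stable derivator are triangulated, the functors $u^\ast,u_!,u_\ast$ are exact, and so are the components of a morphism of stable derivators which preserves zero objects and coCartesian squares. Such a morphism is called \emph{exact}.

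Until the end of Section~\ref{sec_existence}, $\DD$ is a stable derivator which is big or of finite type. Triangulated subcategories are full and replete. For a triangulated subcategory $\cS\subseteq\DD(e)$, let $\DS(J)\subseteq\DD(J)$ consist of the diagrams with all values in $\cS$. The \emph{size} of a category is the number of morphisms of a skeleton.

\begin{lemma}\label{lem_gen}
For a finite direct $J$ in the domain of $\DD$, the triangulated category $\DS(J)$ is generated by the objects $j_!X$ with $j\in J$ and $X\in\cS$.
\end{lemma}
\begin{proof}
The value $(j_!X)_k$ is the sum of copies of $X$ indexed by $\Hom_J(j,k)$, so $j_!X\in\DS(J)$. Let $Y\in\DS(J)$ vanish outside a non-empty cosieve $Z$, and let $j\in Z$ be minimal. The counit $j_!Y_j\to Y$ is invertible at $j$, so its cone vanishes outside the cosieve $Z-\{j\}$. We conclude by induction on $|Z|$.
\end{proof}

Hence $\cS$ is closed under homotopy colimits of these shapes, and dually under homotopy limits. Thus $\DS$ restricts to a stable derivator of finite type.

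\subsection{Gluing of coherent diagrams}

\begin{lemma}\label{lem_glue}
Let a poset $J$ be the union of sieves $A$ and $B_t$, $t\in T$, with $B_s\cap B_t\subseteq A$ for $s\neq t$. Here $T$ is finite, or $T$ is small and $\DD$ is big. Put $I_t=A\cap B_t$. Given $X\in\DD(A)$, $Y_t\in\DD(B_t)$, and isomorphisms $\phi_t\colon X|_{I_t}\to Y_t|_{I_t}$, there are $Z\in\DD(J)$ and isomorphisms
$$\alpha\colon X\to Z|_A,\qquad\beta_t\colon Y_t\to Z|_{B_t}\qquad\text{with}\qquad\beta_t\phi_t=\alpha\ \text{ on } I_t.$$
Between any two such gluings there is an isomorphism compatible with $\alpha$ and the $\beta_t$.
\end{lemma}
\begin{proof}
Let $a,b_t,i_t$ be the inclusions into $J$. The counits and the $\phi_t$ give maps $c_t\colon i_{t!}(X|_{I_t})\to a_!X$ and $d_t\colon i_{t!}(X|_{I_t})\to b_{t!}Y_t$. Choose a distinguished triangle
$$\bigoplus_t i_{t!}(X|_{I_t})\xrightarrow{(c,-d)}a_!X\oplus\bigoplus_t b_{t!}Y_t\longrightarrow Z\longrightarrow{}$$
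and let $\alpha,\beta_t$ be adjoint to the components of the second map. The vanishing of the composite says that $\beta_t\phi_t=\alpha$.

By (Der4), $c_t$ is invertible at $k\in J$ if $(I_t)_{\leq k}=A_{\leq k}$, hence on $B_t$. Similarly, $d_t$ is invertible on $A$ and on $B_s$ for $s\neq t$. Now if $U\to V\oplus W\to Z\to\Sigma U$ is distinguished and $U\to V$ is invertible, then so is $W\to Z$. On $A$ we apply this with $W=a_!X$. On $B_t$ we apply it with $W=b_{t!}Y_t$, in which case $U\to V$ is a triangular matrix with diagonal entries $c_t$ and $-\bigoplus_{s\neq t}d_s$. So $\alpha$ and $\beta_t$ are invertible.

A second gluing $Z'$ receives a map from the middle term of the triangle which vanishes on the first term. It factors through a map $Z\to Z'$, and this is invertible by (Der2).
\end{proof}

\begin{lemma}\label{lem_telescope}
Let $\DD$ be big and let a small poset $P$ be the union of an increasing sequence of sieves $i_n\colon P_n\to P$. Given $X_n\in\DD(P_n)$ and isomorphisms $X_n\cong X_{n+1}|_{P_n}$, let $X$ be a telescope of the sequence $(i_{n!}X_n)$, i.e., a cone of $1-\mathrm{shift}$ on $\bigoplus i_{n!}X_n$. Then the maps $X_n\to X|_{P_n}$ are invertible. Moreover, the counits exhibit every $Y\in\DD(P)$ as a telescope of $(i_{n!}i_n^\ast Y)$.
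\end{lemma}
\begin{proof}
The functor $i_n^\ast$ preserves telescopes and makes the sequence invertible from the $n$-th term on. If $X_n=i_n^\ast Y$, then the counits extend to a map $X\to Y$, which is invertible by (Der2).
\end{proof}

Let $K^\triangleright$ denote the poset $K$ with a new largest element $\infty$.

\begin{lemma}\label{lem_cone}
Let $K$ be a finite poset, $Y\in\DD(K)$, and $f\colon\Hocolim_KY\to X$ a morphism. There are $Z\in\DD(K^\triangleright)$ and isomorphisms $Z|_K\cong Y$ and $Z_\infty\cong X$ which identify the canonical map $\Hocolim_K(Z|_K)\to\Hocolim_{K^\triangleright}Z\cong Z_\infty$ with $f$.
\end{lemma}
\begin{proof}
Let $i\colon K\to K^\triangleright$ be the inclusion and $H=(i_!Y)_\infty\cong\Hocolim_KY$. Let $Z$ be a cone of $(\epsilon,-\infty_!f)\colon\infty_!H\to i_!Y\oplus\infty_!X$. Since $\infty_!$ is extension by zero, $i_!Y\to Z$ is invertible on $K$. Since the counit $\epsilon$ is invertible at $\infty$, so is $\infty_!X\to Z$, and the map $H\to Z_\infty$ corresponds to $f$.
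\end{proof}

\subsection{Families and their amalgamation}

A derivator of finite type cannot be evaluated on an infinite poset, so we introduce a substitute. Let $P$ be \emph{lower finite}, meaning that all $P_{\leq p}$ are finite. For a sieve $U\subseteq P$ let $\fF(U)$ be the set of finite sieves contained in $U$. A set $\fF\subseteq\fF(P)$ is \emph{hereditary} if $A\in\fF$ implies $\fF(A)\subseteq\fF$.

\begin{definition}
A \emph{family} on a hereditary set $\fF$ consists of objects $\xi_A\in\DD(A)$ for $A\in\fF$ and isomorphisms $\tau_{AB}\colon\xi_B|_A\to\xi_A$ for $A\subseteq B$ in $\fF$, such that $\tau_{AC}=\tau_{AB}\circ\tau_{BC}|_A$ whenever $A\subseteq B\subseteq C$. A family on $\fF(P)$ is called a family on $P$.
\end{definition}

Two families which are equal on the intersection of their domains define a family on the union. The union of a chain of families, each extending the previous ones, is also a family. The next proof trades one dimension of amalgamation for one step in cardinality, an idea familiar from Shelah's work on excellent classes \cite{shelah}.

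\begin{proposition}\label{prop_amalg}
Let $U_1,\ldots,U_n$ be sieves of a lower finite poset. In each of the following cases, every family on $\bigcup\fF(U_i)$ extends to $\fF(\bigcup U_i)$.\\
{\rm i)} $n=3$ and all $U_i$ are finite.\\
{\rm ii)} $n=2$ and both $U_i$ are countable.\\
{\rm iii)} $n=2$, $|U_1|\leq\aleph_1$, and $U_2$ is countable.
\end{proposition}
\begin{proof}
Put $U=\bigcup U_i$.

i) By Lemma~\ref{lem_glue} we can glue $\xi_{U_1}$ and $\xi_{U_2}$ to an object $Y\in\DD(U_1\cup U_2)$. On $(U_1\cup U_2)\cap U_3$, both $Y$ and $\xi_{U_3}$ restrict to gluings of $\xi_{U_1\cap U_3}$ and $\xi_{U_2\cap U_3}$, and by the cocycle condition these are gluings along the same isomorphism. So they are compatibly isomorphic. Gluing $Y$ and $\xi_{U_3}$ along such an isomorphism, we obtain $Z\in\DD(U)$ and isomorphisms $\theta_i\colon Z|_{U_i}\to\xi_{U_i}$ such that $\theta_A=\tau_{AU_i}\circ\theta_i|_A$ does not depend on the choice of $i$ with $A\subseteq U_i$. For all other $A\in\fF(U)$ put $\xi_A=Z|_A$ and $\theta_A=\id$. The maps $\theta_A\circ\theta_B^{-1}|_A$ define the extension.

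ii) Exhaust $U$ by finite sieves $\emptyset=R_0\subseteq R_1\subseteq\cdots$. Suppose that the family has been extended to $\fF(U_1)\cup\fF(U_2)\cup\fF(R_m)$. This set meets $\fF(R_{m+1})$ in
$$\fF(U_1\cap R_{m+1})\cup\fF(U_2\cap R_{m+1})\cup\fF(R_m),$$
so by i) the family extends over $\fF(R_{m+1})$. Now take the union over all $m$.

iii) Exhaust $U$ by a continuous chain of countable sieves $R_\alpha$, $\alpha<\omega_1$, with $R_0=U_2$. We extend the family to $\fF(U_1)\cup\fF(R_\alpha)$ by recursion. At successor steps we apply ii) to $U_1\cap R_{\alpha+1}$ and $R_\alpha$, and at limit steps we take unions.
\end{proof}

\section{The cofibration category associated to a diagram}\label{sec_cof}

\subsection{Posets over a poset}

Let $\xi$ be a family on a lower finite poset $P$. For a functor $u\colon K\to P$ from a finite category in the domain of $\DD$ we put $u^\ast\xi=u^\ast\xi_A$, where $A$ is a finite sieve containing the image. Up to canonical isomorphism this is independent of $A$, compatibly with restrictions and natural transformations. Let $\cE$ be the category of finite posets over $P$ and define
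$$F\colon\cE\longrightarrow\DD(e),\qquad(K,u)\longmapsto\Hocolim_Ku^\ast\xi.$$
If $\DD$ is big, $P$ is small, and the family comes from an object $\xi\in\DD(P)$, then the same formula defines $F$ on the category $\cE^+$ of small posets over $P$. All arguments of this subsection apply to both categories. They are similar in spirit to the categories of diagrams used by Szumi\l o \cite{szumilo}.

\begin{lemma}\label{lem_morphism}
The functor $F$ underlies a morphism of prederivators $\cE^{(-)}\to\DD$.
\end{lemma}
\begin{proof}
For $B\colon J\to\cE$, the Grothendieck construction comes with an opfibration $\pi_B\colon\int B\to J$ and a functor $u_B\colon\int B\to P$. Put $X=u_B^\ast\xi$ and $F_J(B)=\pi_{B!}X$. A map $B\to B'$ induces a functor $\int B\to\int B'$ over $J\times P$, and hence a map $F_J(B)\to F_J(B')$. For $v\colon J'\to J$ let $\tilde v\colon\int Bv\to\int B$ be the pullback of $v$. The base change map $F(v^\ast B)\to v^\ast F(B)$ is adjoint to $\tilde v^\ast\eta$, where $\eta\colon X\to\pi_B^\ast\pi_{B!}X$ is the unit. It is invertible, natural in $B$, and compatible with composition of functors.

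Finally, let $\sigma\colon v\to w$ be a natural transformation. It induces $g\colon\int Bv\to\int Bw$, and coCartesian lifts give $\tilde\sigma\colon\tilde v\to\tilde wg$ over $\sigma$ with $u_B\tilde\sigma=\id$. So $\tilde\sigma^\ast$ is the identity on $X$, and its naturality gives $(\pi_B\tilde\sigma)^\ast\circ\tilde v^\ast\eta=g^\ast\tilde w^\ast\eta$. This is the adjoint form of the required compatibility with $\sigma$.
\end{proof}

Call a morphism of $\cE$ a \emph{weak equivalence} if $F$ inverts it. Every morphism whose underlying monotone map is a right adjoint is a weak equivalence.

\begin{lemma}\label{lem_MV}
If $(K,u)\in\cE$ is the union of two sieves $U$ and $V$, then $F$ sends the square formed by $U\cap V,U,V,K$ to a coCartesian square.
\end{lemma}
\begin{proof}
Write the square as $B\colon s\mapsto K_s$. Let $\iota\colon\int B\to\square\times K$ be the inclusion, $X=u^\ast\xi$, and $Y=\iota_!\iota^\ast\pr_K^\ast X$. Then $F_\square(B)$ is the image of $Y$ under the left adjoint $\Hocolim_K\colon\DD^K\to\DD$. It therefore suffices to show that $Y_k\in\DD(\square)$ is coCartesian for each $k\in K$.

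By (Der4), $Y_{(s,k)}$ is the homotopy colimit of $X$ over the poset of pairs $(s',k')\leq(s,k)$ with $k'\in K_{s'}$. The projection from this poset to $(K_s)_{\leq k}$ is natural in $s$ and has the right adjoint section $k'\mapsto(s,k')$. So the underlying diagram of $Y_k$ is $s\mapsto F((K_s)_{\leq k})$. If $k\in U$, then $(U\cap V)_{\leq k}=V_{\leq k}$ and $U_{\leq k}=K_{\leq k}$, and two parallel arrows of $Y_k$ are invertible. The case $k\in V$ is symmetric.
\end{proof}

A \emph{cofibration} in $\cE$ is an isomorphism onto a cosieve $A\subseteq B$ such that, for each $b\in B$, the set $A_{\geq b}$ is empty or has a least element $r(b)$. These are the opposites of Thomason's Dwyer maps \cite{thomason}. The inclusion of $A$ in the sieve which it generates is right adjoint to $r$, and hence a weak equivalence.

By a \emph{cofibration category} we mean a category of cofibrant objects, dual to the notion of \cite{kbrown}. It is \emph{cocomplete} if small coproducts and countable composites of (acyclic) cofibrations exist and are (acyclic) cofibrations.

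\begin{proposition}\label{prop_cof}
The category $\cE$ is a cofibration category, and $F$ sends pushouts along cofibrations to coCartesian squares. The same holds for $\cE^+$. Moreover, $\cE^+$ is cocomplete and $F$ preserves its coproducts.
\end{proposition}
\begin{proof}
Weak equivalences satisfy 2-out-of-6. Isomorphisms and the maps $\emptyset\to K$ are cofibrations. For cofibrations $A\subseteq B\subseteq C$ and $c\in C$, the set $A_{\geq c}$ is empty or equal to $A_{\geq b}$ for the least $b\in B_{\geq c}$. So cofibrations compose.

Let $A\subseteq B$ be a cofibration, $V\subseteq B$ the sieve generated by $A$, and $f\colon A\to A'$ a morphism. Order $B'=A'\sqcup(B-A)$ by the orders on the two parts together with the relations $b\leq a'$ for $b\in V-A$ and $fr(b)\leq a'$. This is the pushout, and $A'\subseteq B'$ is a cofibration which generates the sieve $V'=A'\cup(V-A)$. In the diagram
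$$\begin{array}{ccccc}V-A&\longrightarrow&V&\longrightarrow&V'\\ \downarrow&&\downarrow&&\downarrow\\ B-A&\longrightarrow&B&\longrightarrow&B'\end{array}$$
Lemma~\ref{lem_MV} applies to the left and to the outer square. By cancellation, $F$ sends the right square to a coCartesian one. Since $A\to V$ and $A'\to V'$ are weak equivalences, the same is true of the pushout square. In particular, acyclic cofibrations are stable under pushout.

Let $Z$ be the poset $0>1<2>3<4$. Then $K\times\{0,4\}\subseteq K\times Z$ is a cofibration, and we claim that the projection $K\times Z\to K$ is a weak equivalence. If $Z'\subseteq Z$ has a largest element, then $K\times Z'\to K$ has a right adjoint section and so is a weak equivalence. This applies to the sieves $\{0,1\}$, $\{1,2,3\}$, $\{3,4\}$ and to their intersections $\{1\}$ and $\{3\}$. Two applications of Lemma~\ref{lem_MV} prove the claim. So there are functorial cylinders, and mapping cylinders give functorial factorizations.

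In $\cE^+$ the assertions about coproducts are immediate since $\DD$ is big. Let $A$ be the union of a sequence of cofibrations $A_0\subseteq A_1\subseteq\cdots$. Each $A_n\subseteq A$ is a cofibration; let $V_n$ be the sieve it generates. Applying $\Hocolim_A$ to the last statement of Lemma~\ref{lem_telescope}, we see that $F(A)$ is a telescope of the objects $F(V_n)\cong F(A_n)$. If all $A_n\to A_{n+1}$ are acyclic, then so is $A_0\to A$.
\end{proof}

We need the following facts. Part i) is due to K.~Brown \cite{kbrown}. For the others see \cite[7.5.6, 7.6.17, 7.7.4, 7.9.8]{cisinski}, and also \cite{KS,lenz}.

\begin{theorem}\label{thm_cited}
Let $\gamma\colon\cE\to\cC$ be the $\infty$-categorical localization of a cofibration category at its weak equivalences.\\
{\rm i)} Every morphism $\gamma K\to\gamma L$ in $\Ho(\cC)$ has the form $\gamma(s)^{-1}\gamma(f)$ with $s$ a weak equivalence.\\
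{\rm ii)} $\cC$ has finite colimits, and $\gamma$ preserves the initial object and pushouts along cofibrations.\\
{\rm iii)} For finite direct $J$, the functor $\cE^J\to\cC^J$ is a localization at the levelwise weak equivalences.\\
{\rm iv)} If $\cE$ is cocomplete, then $\cC$ has small colimits, $\gamma$ preserves coproducts, and {\rm iii)} holds for all small $J$.
\end{theorem}

Let $\cC$ and $\cC^+$ be the localizations of our categories $\cE$ and $\cE^+$. By (Der2), the morphism of Lemma~\ref{lem_morphism} inverts levelwise weak equivalences. It thus descends to morphisms
$$F\colon\DD_\cC\to\DD\quad\text{on finite shapes}\qquad\text{and}\qquad F^+\colon\DD_{\cC^+}\to\DD\quad\text{on }\Cat.$$
Both preserve initial objects. They also preserve coCartesian squares, since by iii) every span is equivalent to the image of a span one of whose legs is a cofibration. The functor $F^+_e$ preserves small coproducts, and $F_e$ is conservative by i).

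\subsection{Saturated families}

Suppose now that all values $p^\ast\xi$ lie in a triangulated subcategory $\cS\subseteq\DD(e)$. Then $F$ takes values in $\DS$.

\begin{definition}
A \emph{task} for $(P,\xi)$ is an object $K\in\cE$ together with a morphism $f\colon F(K)\to X$ in $\cS$. It is \emph{solved} if there are a diagram $K\xrightarrow{s}K_1\xleftarrow{t}K_2\xrightarrow{g}K_3$ in $\cE$ with weak equivalences $s,t$ and an isomorphism $\theta\colon F(K_3)\to X$ such that $f=\theta F(g)F(t)^{-1}F(s)$. The family is \emph{$\cS$-saturated} if all tasks are solved.
\end{definition}

\begin{proposition}\label{prop_saturated}
If $\xi$ is $\cS$-saturated, then $\cC$ is stable and $F\colon\DD_\cC\to\DS$ is an equivalence of derivators of finite type.
\end{proposition}
\begin{proof}
By saturation, every morphism $Fa\to X$ in $\cS$ has the form $\theta\circ Fg$ for a morphism $g\colon a\to c$ of $\Ho(\cC)$ and an isomorphism $\theta$. Taking $a$ initial shows that $F_e\colon\Ho(\cC)\to\cS$ is essentially surjective. Given $f\colon Fa\to Fb$, apply the same remark to $(f,\id)\colon F(a\sqcup b)\to Fb$. We get $(g,s)\colon a\sqcup b\to c$ with $Fs$ invertible. Then $s$ is invertible and $f=F(s^{-1}g)$. So $F_e$ is full.

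Let $f,g\colon a\to b$ satisfy $Ff=Fg$. Let $q\colon b\to c$ be the pushout in $\cC$ of the codiagonal $\nabla\colon a\sqcup a\to a$ along $(f,g)$, so that $qf=qg$. The image of this square is coCartesian, and so induces an isomorphism between the cones of $F\nabla$ and $Fq$. The connecting morphism of $Fq$ is thus that of $F\nabla$ followed by $\Sigma F(f,g)$. It vanishes because $F(f,g)$ factors through $F\nabla$. Hence $Fq$ has a retraction, which by fullness has the form $Fr$. Then $rq$ is invertible and $f=g$. We have shown that $F_e$ is an equivalence.

In particular, if $0\in\cC$ is initial, then every object has a unique homotopy class of maps to $0$. Applying this to $x$ and to the finite colimits $S^n\otimes x$ shows that $\Map(x,0)$ is contractible. So $\cC$ is pointed. Since $F_e\Sigma\cong\Sigma F_e$, the suspension is an autoequivalence of $\Ho(\cC)$. Therefore $\Map(x,y)\to\Map(\Sigma x,\Sigma y)$ is bijective on $\pi_0$ and on all homotopy groups at the zero map. As $x$ is a suspension, this is a loop map and hence an equivalence. Thus $\Sigma$ is an autoequivalence of $\cC$, and $\cC$ is stable by \cite[1.4.2.27]{HA}.

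Now $F$ is an exact morphism of stable derivators. It commutes with the functors $j_!$, since these are given pointwise by finite sums. By adjunction, $F_J$ is bijective on $\Hom(j_!x,Y)$ for all $x$ and $Y$. By Lemma~\ref{lem_gen} for $\DD_\cC$ it is fully faithful. Its essential image is then a triangulated subcategory containing all $j_!X$ with $X\in\cS$, and so equals $\DS(J)$.
\end{proof}

\section{The existence of models}\label{sec_existence}

\subsection{Derivators of finite type}

A single task can be solved by a finite extension.

\begin{lemma}\label{lem_task}
Let $(K,u)$ and $f\colon F(K)\to X$ form a task, and let $A\subseteq P$ be the sieve generated by $u(K)$. There are a finite poset $A'$ containing $A$ as a sieve, an object $\xi'\in\DS(A')$, and an isomorphism $\xi'|_A\cong\xi_A$ such that the corresponding task for $(A',\xi')$ is solved.
\end{lemma}
\begin{proof}
Let $K'$ and $K''$ be copies of $K$. Order $A_1=A\sqcup K'\sqcup K''$ by the orders on the three parts together with
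$$a\leq k'\ \text{ if }a\leq u(k),\qquad\qquad l''\leq k'\ \text{ if }l\leq k.$$
There is a monotone retraction $\rho\colon A_1\to A$ with $\rho(k')=\rho(k'')=u(k)$. Let $A'$ be obtained from $A_1$ by adding an element $\infty$ which lies above precisely the elements of $K''$. Then $A'$ is the union of the sieves $A_1$ and $K''\cup\{\infty\}\cong K^\triangleright$, which meet in $K''$. Let $\xi'$ be a gluing of $\rho^\ast\xi_A$ and of the diagram which Lemma~\ref{lem_cone} associates to $u^\ast\xi$ and $f$.

Let $\Lambda$ be the poset $0<1>2$, and define $v\colon K\times\Lambda\to A'$ by sending $(k,0),(k,1),(k,2)$ to $u(k),k',k''$. We obtain maps
$$K\times\{0\}\longrightarrow K\times\Lambda\longleftarrow K\times\{2\}\longrightarrow K^\triangleright$$
over $A'$. Since $\rho v=u\circ\pr$, we have $v^\ast\xi'\cong\pr^\ast u^\ast\xi$. The projection $\pr\colon K\times\Lambda\to K$ has a right adjoint section and so induces an isomorphism of homotopy colimits. The first two maps are sections of $\pr$ and hence both induce its inverse. The third map induces $f$.
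\end{proof}

\begin{theorem}\label{thm_finite}
Let $\DD$ be a stable derivator of finite type and let $\cS\subseteq\DD(e)$ be a triangulated subcategory of size at most $\aleph_2$. Then $\DS$ has a model. In particular, $\DD$ has a model if $\DD(e)$ has size at most $\aleph_2$.
\end{theorem}
\begin{proof}
We construct lower finite posets $P_\alpha$, $\alpha<\omega_2$, of cardinality at most $\aleph_1$, each a sieve in the later ones, together with $\cS$-valued families $\xi_\alpha$ on them which extend each other. Start with $P_0=\emptyset$, and take unions at limit ordinals.

Up to isomorphism there are at most $\aleph_2$ tasks for $(P_\alpha,\xi_\alpha)$. As soon as this pair has been constructed, we list them as $t(\alpha,\zeta)$, $\zeta<\omega_2$. Fix in advance a surjection $\alpha\mapsto(\beta_\alpha,\zeta_\alpha)$ from $\omega_2$ to $\omega_2\times\omega_2$ with $\beta_\alpha\leq\alpha$. At step $\alpha$ we apply Lemma~\ref{lem_task} to $t(\beta_\alpha,\zeta_\alpha)$ and put $P_{\alpha+1}=P_\alpha\cup_AA'$. The object $\xi'$ and the isomorphism $\xi'|_A\cong(\xi_\alpha)_A$ define a family on $A'$ which is equal to $\xi_\alpha$ on $\fF(A)$. By Proposition~\ref{prop_amalg}~iii), the two families have a common extension $\xi_{\alpha+1}$.

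Every task for the union $(P,\xi)$ of this chain is a task for some $(P_\alpha,\xi_\alpha)$, and is solved at some stage. So $\xi$ is $\cS$-saturated, and Proposition~\ref{prop_saturated} applies.
\end{proof}

By passing to $\DD^J$, the theorem applies equally to triangulated subcategories of any value $\DD(J)$. It also has a consequence for derivators of arbitrary size. Regard a prederivator of finite type as a structure for the following countable language. There are sorts for the objects and the morphisms of $\DD(J)$, with $J$ in a skeleton of the domain, and symbols for the category structures, the functors $u^\ast$, and the transformations $\sigma^\ast$.

\begin{corollary}\label{cor_transfer}
Let $\varphi$ be a first-order sentence in this language whose truth is invariant under equivalence of derivators. If $\varphi$ holds in $\DD_\cC$ for every small stable $\infty$-category $\cC$, then it holds in every stable derivator of finite type.
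\end{corollary}
\begin{proof}
The axioms of a stable derivator of finite type are first-order. Indeed, (Der3) asserts the existence of universal arrows, (Der4) says that certain universal arrows induce others, and being (co)Cartesian means that a certain identity map is a universal arrow. The remaining axioms are visibly first-order. By the L\"owenheim--Skolem theorem, $\DD$ has a countable elementary substructure. This is a stable derivator, and the proof of Theorem~\ref{thm_finite} gives it a small model. So it satisfies $\varphi$, and hence so does $\DD$.
\end{proof}

\subsection{Big derivators}

We will use that the homotopy category of a presentable stable $\infty$-category is well generated, and that well generated categories satisfy Brown representability \cite{neeman}.

\begin{lemma}\label{lem_allshapes}
Let $\DD$ be big, $\cA$ a presentable stable $\infty$-category, and $G\colon\DD_\cA\to\DD$ an exact morphism such that $G_e$ preserves coproducts. Let $\cB\subseteq\cA$ be a full replete stable subcategory such that $\Hom(a,b)\to\Hom(Ga,Gb)$ is bijective for all $a\in\cA$ and $b\in\cB$. If $\cS$ is the essential image of $\cB$, then $G$ restricts to an equivalence $\DD_\cB\to\DS$ of prederivators on $\Cat$.
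\end{lemma}
\begin{proof}
Checking pointwise, we see that each $G_J$ preserves coproducts and that $G$ commutes with the functors $j_!$. The objects $j_!a$ generate $\Ho(\cA^J)$ as a localizing subcategory. Hence $G_J$ is bijective on $\Hom(X,Y)$ for all $X\in\cA^J$ and $Y\in\cB^J$.

Let $Z\in\DS(J)$. The functor $\Hom(G_J-,Z)$ is cohomological and sends coproducts to products. Its values are small, since they are so on the generators. It is therefore represented by some $R\in\cA^J$, with universal element $\epsilon\colon GR\to Z$. Testing on the objects $j_!a$ shows that $(R_j,\epsilon_j)$ represents $\Hom(G_e-,Z_j)$. By assumption, this functor is also represented by any $b\in\cB$ with an isomorphism $Gb\cong Z_j$. So $R_j\in\cB$ and $\epsilon_j$ is invertible. By (Der2), $\epsilon$ is invertible.
\end{proof}

\begin{theorem}\label{thm_small}
Let $\DD$ be a big stable derivator.\\
{\rm i)} For every essentially small triangulated subcategory $\cS\subseteq\DD(e)$ there are a small stable $\infty$-category $\cC$ and an equivalence $\DD_\cC\simeq\DS$ of prederivators on $\Cat$.\\
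{\rm ii)} The derivator $\DD$ has a presentable model if and only if $\DD(e)$ is well generated.
\end{theorem}
\begin{proof}
i) We construct small lower finite posets $P_n$ and objects $\xi_n\in\DS(P_n)$, starting from $P_0=\emptyset$. Apply Lemma~\ref{lem_task} to a small set of representatives $t$ of the tasks for $(P_n,\xi_n)$. Let $P_{n+1}$ be obtained from $P_n$ by attaching each $A'_t$ along $A_t$, and let $\xi_{n+1}$ be a gluing of $\xi_n$ and all $\xi'_t$ as in Lemma~\ref{lem_glue}. By Lemma~\ref{lem_telescope} there is an object $\xi$ on $P=\bigcup P_n$ which restricts to the $\xi_n$. Every task involves only some $P_n$, so $\xi$ is $\cS$-saturated. By Proposition~\ref{prop_saturated}, the localization $\cC$ of $\cE$ is stable and $\Ho(\cC)\simeq\cS$.

The functor $\cC\to\cC^+$ preserves finite colimits, and so extends to a functor $\Ind(\cC)\to\cC^+$ which preserves small colimits. Composing with $F^+$ gives an exact morphism $G\colon\DD_{\Ind(\cC)}\to\DD$ such that $G_e$ preserves coproducts and extends $F_e$. The objects $a$ for which $\Hom(a,c)\to\Hom(Ga,Gc)$ is bijective for all $c\in\cC$ form a localizing subcategory containing $\cC$, and hence exhaust $\Ind(\cC)$. So Lemma~\ref{lem_allshapes} applies with $\cB=\cC$.

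ii) Only the sufficiency needs proof. By \cite{neeman,krause}, there is a small regular cardinal $\mu$ for which the $\mu$-compact objects form an essentially small triangulated subcategory $\cS$ with the following properties. It is closed under coproducts of fewer than $\mu$ objects, it generates $\DD(e)$ as a localizing subcategory, and
\begin{itemize}
\item[$(\ast)$] every morphism $s\to\bigoplus_{i\in I}y_i$ with $s\in\cS$ factors through a sum of morphisms $s_i\to y_i$, $i\in I'$, where $s_i\in\cS$ and $I'\subseteq I$ has fewer than $\mu$ elements.
\end{itemize}
Take $\cC$ and $G$ as in i). A coproduct in the homotopy category of a stable $\infty$-category is a coproduct in the $\infty$-category, so $\cC$ has $\mu$-small colimits. The presentable stable $\infty$-category $\cA=\Ind_\mu(\cC)$ is the localization of $\Ind(\cC)$ at the comparison maps from $\mu$-small coproducts formed in $\Ind(\cC)$ to those formed in $\cC$. As $G$ inverts these maps, it annihilates the kernel of the localization. So the restriction of $G$ to $\cA\subseteq\Ind(\cC)$ is exact and preserves coproducts. Note that $\cC$ is closed in $\cA$ under $\mu$-small coproducts. It also satisfies $(\ast)$ in $\Ho(\cA)$, because its objects are $\mu$-compact and each $y_i$ is a $\mu$-filtered colimit of them.

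Let $\mathcal Y$ be the class of $y\in\cA$ such that $\Hom(c,y)\to\Hom(Gc,Gy)$ is bijective for all $c\in\cC$. It is triangulated and contains $\cC$. We claim that $y=\bigoplus y_i$ lies in $\mathcal Y$ if all $y_i$ do. Surjectivity follows from $(\ast)$ in $\DD(e)$, since both factors can be lifted. For injectivity, let $h\colon c\to y$ satisfy $Gh=0$. By $(\ast)$ in $\Ho(\cA)$ we may assume that there are fewer than $\mu$ summands and that $h=(\bigoplus t_i)h'$, with $t_i\colon c_i\to y_i$ and $c_i\in\cC$. The fibers $z_i$ of the $t_i$ lie in $\mathcal Y$, and $Gh'$ lifts to $G(\bigoplus z_i)$. By the surjectivity just proved, the lift comes from a map $c\to\bigoplus z_i$. This map lifts $h'$ because $G$ is faithful on $\Ho(\cC)$. So $h=0$.

Thus $\mathcal Y=\cA$. Arguing in the first variable as in i), we find that $G_e$ is fully faithful on $\Ho(\cA)$. Its essential image is localizing and contains $\cS$, so it is $\DD(e)$. Now apply Lemma~\ref{lem_allshapes} with $\cB=\cA$.
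\end{proof}

Presentable $\infty$-categories underlie combinatorial model categories \cite[A.3.7.6]{HTT}. So every big stable derivator with compactly generated, or just well generated, underlying category is the derivator of a stable combinatorial model category.

\section{Derivators without models}\label{sec_without}

\subsection{The construction}

Let $\lambda\leq\kappa$ be an uncountable regular cardinal. A \emph{$\lambda$-tower} is a functor from $\lambda^\op$ to small abelian groups. We have $\Lim{n}M=\operatorname{Ext}^n(\ZZ,M)$, where $\ZZ$ is the constant tower. Let $x_\beta$ be the projective tower which is $\ZZ$ at the levels $\alpha\leq\beta$ and zero elsewhere. Every tower $M$ embeds in the tower $\alpha\mapsto\prod_{\beta\leq\alpha}M(\beta)$, on which all higher derived limits vanish.

Suppose that $\Lim4M\neq0$ for some $\lambda$-tower $M$. Then there are short exact sequences of towers
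\begin{equation}\label{eq_ses}
0\to K_i\to E_i\to K_{i-1}\to0\qquad(1\leq i\leq4),\qquad K_0=\ZZ,
\end{equation}
such that the composite $\ZZ=\Lim0K_0\to\Lim4K_4$ of the connecting homomorphisms is non-zero. Indeed, put $K_4=M$ and use the above embedding for $i=4,3,2$. Then $\operatorname{Ext}^1(\ZZ,K_1)\cong\Lim4M$, and we take for $E_1$ a non-split extension.

\begin{theorem}\label{thm_counter}
Given sequences \eqref{eq_ses} with this property, there are a stable derivator $\DD$ on $\Cat$ with small morphism sets and a triangulated subcategory $\cS\subseteq\DD(e)$ such that:\\
{\rm i)} there is no fully faithful exact functor from $\cS$ to the homotopy category of a stable $\infty$-category;\\
{\rm ii)} $\DD$ sends disjoint unions of fewer than $\lambda$ categories to products, and $\DD(e)$ has size at most $\kappa$;\\
{\rm iii)} if all groups $K_i(\alpha)$ have at most $\lambda$ elements, then $\cS$ has size at most $\lambda$.
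\end{theorem}

The idea is that the non-zero class $\ZZ\to K_4[4]$ vanishes on every initial segment of $\lambda$, with a $2$-connected space of null-homotopies. Derivators form only a $2$-category and cannot distinguish such a space from a point.

\begin{proof}
\emph{Step 1: the null-homotopies.} Let $\cT$ be the $\infty$-category of functors from $\lambda^\op$ to the derived $\infty$-category of $\ZZ$. The connecting morphisms of \eqref{eq_ses} define a diagram
$$W\colon[4]\to\cT,\qquad K_0\to K_1[1]\to K_2[2]\to K_3[3]\to K_4[4].$$
Let $Q$ be the poset obtained from $[4]$ by adding an element $o$ with $0<o<4$, incomparable to $1,2,3$. Consider the $\infty$-category of triples $(\alpha,V,\epsilon)$ with $\alpha\in\lambda$, $V\colon Q\to\cT$, and $\epsilon\colon V|_{[4]}\to W$. Let $\cI$ be the full subcategory on which $V(o)\simeq0$, all values of $V$ vanish at the levels above $\alpha$, and $\epsilon$ is invertible at the levels up to $\alpha$.

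We claim that $\cI\to\lambda$ is surjective on objects, and that the mapping space from an object over $\alpha$ to an object over $\alpha'\geq\alpha$ is simply connected. Let $Y_\alpha$ be the space of those extensions to $Q$ of the restriction of $W$ to the levels up to $\alpha$ which vanish at $o$. Extension by zero is left adjoint to this restriction. So each point of $Y_\alpha$ gives an object over $\alpha$, and the mapping space in question is a space of paths in $Y_\alpha$. The nerve of $Q$ is $\Delta^4\cup_{\Delta^1}\Delta^2$. Hence $Y_\alpha$ is the space of null-homotopies of the restricted composite $K_0\to K_4[4]$. This composite is a point of $\Map(x_\alpha,K_4[4])$, an Eilenberg--Mac\,Lane space of type $(K_4(\alpha),4)$. So $Y_\alpha$ is non-empty and of type $(K_4(\alpha),3)$, which proves the claim.

Write $h_2$ for the homotopy $2$-category, obtained by replacing mapping spaces with their fundamental groupoids. We have shown that $h_2\cI\to\lambda$ is a biequivalence.

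\emph{Step 2: a diagram of stable $\infty$-categories.} Let $\cB$ be the free stable $\infty$-category on $Q$, i.e., the stable subcategory of the spectral presheaves on $Q$ generated by the representables $\hat q$. Each $V$ extends functorially to an exact functor $V\colon\cB\to\cT$. Similarly, $W$ extends to the stable subcategory $\cB_0$ generated by $\hat0,\ldots,\hat4$. Let $\cT_\alpha\subseteq\cT$ be the stable subcategory generated by the $x_\beta$ with $\beta\leq\alpha$.

For $m=(\alpha,V,\epsilon)\in\cI$ let $\cC_m$ be the comma $\infty$-category of triples $(t,b,t\to V(b))$ with $t\in\cT_\alpha$ and $b\in\cB$. It is small and stable, and its mapping spectra are
\begin{equation}\label{eq_map}
\map\big((t,b),(t',b')\big)\simeq\map(t,t')\times_{\map(t,V(b'))}\map(b,b').
\end{equation}
The $\cC_m$ are the fibers of a coCartesian fibration over $\cI$, obtained from the target projection $\Fun([1],\cT)\to\cT$. They thus form a functor on $\cI$, where $m\to m'$ acts by composition with $V(b)\to V'(b)$. This map is invertible at the levels up to $\alpha$, so by \eqref{eq_map} the exact functors $\cC_m\to\cC_{m'}$ are fully faithful.

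Put $\widehat\cC_m=\Ind(\Pro(\cC_m))$, using small (co)filtered diagrams. This is a locally small, cocomplete, stable $\infty$-category with at most $\kappa$ equivalence classes of objects, and it contains $\cC_m$. The induced functors $\widehat\cC_m\to\widehat\cC_{m'}$ are fully faithful and preserve colimits. The $\infty$-categories $\Pro(\cC_m)$ have small products which are preserved by the transition functors. In presheaves on $\Pro(\cC_m)$, products distribute over filtered colimits:
$$\prod_i\operatorname*{colim}_{j\in J_i}y_{i,j}\ \simeq\operatorname*{colim}_{(j_i)\in\prod J_i}\ \prod_iy_{i,j_i}.$$
Hence the $\widehat\cC_m$ also have small products, preserved by the transition functors. So they are bicomplete, and the transition functors preserve all Kan extensions.

\emph{Step 3: the derivator.} An inverse of $h_2\cI\to\lambda$ gives objects $m(\alpha)$ and a pseudofunctor $\alpha\mapsto\DD_\alpha=\DD_{\widehat\cC_{m(\alpha)}}$ to the $2$-category of big stable derivators, strict morphisms, and modifications. Denote its transition morphisms by $f_{\gamma\alpha}$. Let $\DD(J)$ have as objects the pairs $(\alpha,X)$ with $X\in\DD_\alpha(J)$, and put
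$$\Hom\big((\alpha,X),(\beta,Y)\big)=\operatorname*{colim}_{\gamma\geq\alpha,\beta}\Hom(f_{\gamma\alpha}X,f_{\gamma\beta}Y).$$
This defines a prederivator. The morphisms $\DD_\alpha\to\DD$ are fully faithful, and any family of fewer than $\lambda$ objects lies in the essential image of one of them. Since the $f_{\gamma\alpha}$ preserve Kan extensions, those of $\DD_\alpha$ are Kan extensions in $\DD$. Each axiom of a stable derivator, strongness included, can therefore be checked in a single $\DD_\alpha$, and the same reasoning gives ii).

Let $\cS$ be the union of the essential images of the $\Ho(\cC_{m(\alpha)})$. It is generated by the objects $(x_\beta,0)$ and $(0,\hat q)$. Under the assumption of iii), formula \eqref{eq_map} shows that the graded morphism groups between these have at most $\lambda$ elements, and iii) follows.

\emph{Step 4: the obstruction.} In $\cC_m$ put $X_\beta=(\Omega x_\beta,0)$ for $\beta\leq\alpha$, and $\iota(b)=(0,b)$. By \eqref{eq_map} we have $\map(X_\beta,X_\gamma)\simeq x_\gamma(\beta)$ and $\map(X_\beta,\iota b)\simeq V(b)(\beta)$. For $b\in\cB_0$, the map $\epsilon$ identifies the latter with $W(b)(\beta)$. All of this is natural in $m\in\cI$. We therefore obtain a functor $X_\bullet\colon\lambda\to\cS$ and an exact functor $\iota\colon\Ho(\cB)\to\cS$ such that
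\begin{itemize}
\item[(a)] $\Hom(X_\beta,\Sigma^nX_\gamma)=0$ for $n\neq0$;
\item[(b)] $\Hom(X_\beta,\Sigma^n\iota\hat o)=0$ for all $n$;
\item[(c)] the towers $\Hom(X_\bullet,\iota b)$ and $\pi_0W(b)$ are isomorphic, naturally in $b\in\Ho(\cB_0)$.
\end{itemize}

Suppose that $\cS$ is a triangulated subcategory of $\Ho(\cD)$ for a stable $\infty$-category $\cD$. By (a), the mapping spaces between the $X_\beta$ are discrete, so $X_\bullet$ lifts to a functor $\lambda\to\cD$. We get an exact functor $H=\map(X_\bullet,-)$ from $\cD$ to towers of spectra. Put $k_i=\Sigma^{-i}\hat\imath$, and complete the arrows of $[4]$ to distinguished triangles
$$k_i\to e_i\to k_{i-1}\to\Sigma k_i$$
in $\Ho(\cB_0)$. By (c), the towers $H\iota k_i$ and $H\iota e_i$ have homotopy only in degree zero. Up to isomorphism and signs, $H\iota$ therefore sends these triangles to the triangles of the short exact sequences \eqref{eq_ses}. On such towers, $\pi_{-n}\lim$ and $\Lim{n}$ agree as $\delta$-functors. So the composite $\hat0\to\hat4$ induces a non-zero map $\ZZ\to\Lim4K_4$ under $\pi_0\lim H\iota$. But it factors through $\hat o$, and $H\iota\hat o=0$ by (b). This contradiction proves i).
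\end{proof}

\begin{corollary}\label{cor_sharp}
There is a stable derivator of finite type whose underlying triangulated category has size $\aleph_3$ and does not embed in the homotopy category of a stable $\infty$-category. There is also a stable derivator on $\Cat$, in the sense of \cite{groth}, whose underlying category admits no such embedding.
\end{corollary}
\begin{proof}
By Mitchell's theorem \cite{mitchell}, the constant $\omega_n$-tower $\ZZ$ has projective dimension exactly $n+1$. Take $\lambda=\omega_3$, and let \eqref{eq_ses} come from a projective resolution of $\ZZ$ by sums of at most $\aleph_3$ towers $x_\beta$. Its class in $\operatorname{Ext}^4(\ZZ,K_4)$ is non-zero, since otherwise $K_3$ would be projective. Theorem~\ref{thm_counter} provides the two derivators $\DS$ and $\DD$. The size of $\cS$ is at most $\aleph_3$, and it is not smaller by Theorem~\ref{thm_finite}.
\end{proof}

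Thus the bound in Theorem~\ref{thm_finite} is optimal, and Theorem~\ref{thm_small}~i) fails if (Der1) is imposed only for finite families.

\subsection{Locally small big derivators}

Call a derivator \emph{locally small} if $\DD(e)$ has small morphism sets and size at most $\kappa$.

\begin{theorem}\label{thm_large}
The following statements about $\kappa$ are equivalent.\\
{\rm i)} Every locally small big stable derivator has a model.\\
{\rm ii)} The underlying triangulated category of every locally small big stable derivator is equivalent to the homotopy category of a stable $\infty$-category.\\
{\rm iii)} We have $\Lim4M=0$ for every $\kappa$-tower $M$.
\end{theorem}
\begin{proof}
Clearly i) implies ii), and ii) implies iii) by Theorem~\ref{thm_counter} with $\lambda=\kappa$. Assume iii). By dimension shifting, $\Lim{n}$ vanishes on all $\kappa$-towers for $n\geq4$.

Write $\DD(e)$ as an increasing union of essentially small triangulated subcategories $\cS_\alpha$, $\alpha<\kappa$. Since $\kappa$ is regular, $\DD$ is the union of the $\DD\langle\cS_\alpha\rangle$. By Theorem~\ref{thm_small}, these have small models $\cC_\alpha$. Arlin \cite{arlin} has shown that for small $\infty$-categories $\cC$ and $\cC'$, the category $\Ho(\Fun(\cC,\cC'))$ is equivalent to the category of morphisms $\DD_\cC\to\DD_{\cC'}$ of prederivators on $\Cat$. So the chain of inclusions comes from a pseudofunctor $\alpha\mapsto\cC_\alpha$. Its transition functors are exact and fully faithful on homotopy categories, hence fully faithful. We thus have a functor $\kappa\to h_2\cK$, where $\cK$ is the $\infty$-category of small $\infty$-categories and fully faithful functors.

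We claim that it lifts to $\cK$. Composition with a morphism of $\cK$ induces inclusions of path components on mapping spaces. So every morphism is Cartesian for $\cK\to h_2\cK$. As this functor is also surjective on objects and on homotopy classes of morphisms, it is equivalent to a right fibration. Its fibers are those of the $2$-truncation of the core of $\cK$, so they are $2$-connected and have small homotopy groups. Its pullback to $\kappa$ is classified by a functor $Y$ from $\kappa^\op$ to such spaces, and we need a point of $\lim Y$. The tower $\tau_{\leq2}Y$ is contractible. For $n\geq3$, the obstruction to lifting a point of $\lim\tau_{\leq n-1}Y$ to $\lim\tau_{\leq n}Y$ lies in $\Lim{n+1}\pi_nY$ \cite[\S7.2.2]{HTT}, which is zero. So $\lim Y\simeq\lim_n\lim\tau_{\leq n}Y$ is non-empty.

Let $\cC$ be the colimit of a lift, a large stable $\infty$-category. Every small diagram in $\cC$ lies in one of the full subcategories $\cC_\alpha$. Hence $\DD_\cC$ is the pseudo-colimit of the $\DD_{\cC_\alpha}$, and so is equivalent to $\DD$.
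\end{proof}

It remains to discuss condition iii). The following proposition is essentially due to Bergfalk and Lambie-Hanson \cite{BLH}. We include a proof in the form needed here.

\begin{proposition}\label{prop_set}
If $\kappa$ is weakly compact, then $\Lim4$ vanishes on all $\kappa$-towers. If $V=L$, then the converse holds.
\end{proposition}
\begin{proof}
The groups $\Lim{n}M$ are computed by cochains which assign an element of $M(\alpha_0)$ to each $\alpha_0<\cdots<\alpha_n$. On a successor ordinal this complex is acyclic in positive degrees. Given a $4$-cocycle $z$ on $\kappa$, the primitives of its restrictions to the ordinals $\delta<\kappa$ thus form a tree of height $\kappa$ with small levels. If $\kappa$ is weakly compact, there is a cofinal branch, and $z$ is a coboundary.

For the converse let $A$ be free abelian of rank $\aleph_3$, and let $M(\alpha)=\bigoplus_{\beta<\alpha}A$ with the projections as transition maps. We first show that $\Lim3(M|_\delta)\neq0$ if $\delta$ has cofinality $\omega_3$. Passing to a cofinal sequence and a direct summand, we may assume $\delta=\omega_3$. Then $M|_\delta$ is the quotient of a constant tower by $N=\bigoplus_\beta x_\beta\otimes A$, so $\Lim3(M|_\delta)\cong\Lim4N$. The tower $N$ surjects onto the tower $K_4$ of Corollary~\ref{cor_sharp}, and $\Lim5$ vanishes on $\omega_3$. Hence $\Lim4N\neq0$.

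Let $V=L$ and let $\kappa$ not be weakly compact. By Jensen's theorems (see \cite[Chapters IV and VII]{devlin}), there are a stationary set $E\subseteq\kappa$ of ordinals of cofinality $\omega_3$ and closed unbounded sets $C_\delta\subseteq\delta$, for the limit ordinals $\delta<\kappa$, with the following properties. Every limit point $\gamma<\delta$ of $C_\delta$ satisfies $\gamma\notin E$ and $C_\gamma=C_\delta\cap\gamma$. Moreover $\diamondsuit(E)$ holds, so there are $3$-cochains $g_\delta$ on $\delta$ such that every $3$-cochain on $\kappa$ restricts to $g_\delta$ for some $\delta\in E$.

We construct a $4$-cocycle $z$ by recursion. Extending it from $\delta$ to $\delta+1$ amounts to choosing a primitive $b_\delta=\pm z(-,\delta)$ of $z|_\delta$. Extension by zero then makes $b_\delta$ a primitive on $\delta+1$. By acyclicity, a primitive on a successor ordinal extends to every larger successor ordinal on which $z$ is defined. For limit ordinals $\delta\notin E$ we require that $b_\delta|_\gamma=b_\gamma$ for all limit points $\gamma<\delta$ of $C_\delta$.

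If $\delta$ is zero or a successor, choose any primitive. If $\delta$ is a limit ordinal in which the limit points $\gamma$ of $C_\delta$ are cofinal, take the union of the $b_\gamma$. Otherwise $\delta$ has cofinality $\omega$. We then start from $b_\gamma$ for the largest limit point $\gamma$, or for $\gamma=0$ if there is none, and extend along a cofinal sequence of successor ordinals. Finally, if $\delta\in E$ and the primitive so obtained differs from $g_\delta$ by a coboundary, we add to it a cocycle representing a non-zero class in $\Lim3(M|_\delta)$.

If $b$ were a primitive of $z$ on $\kappa$, then $b|_\delta-b_\delta$ would be a coboundary for all $\delta$, by acyclicity on $\delta+1$. This fails at any $\delta\in E$ with $b|_\delta=g_\delta$. So $\Lim4M\neq0$.
\end{proof}

\begin{corollary}
If $\kappa$ is weakly compact, then every locally small big stable derivator has a model. If $V=L$, then this conclusion holds if and only if $\kappa$ is weakly compact.
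\end{corollary}

\begin{remark}
Theorem~\ref{thm_large} itself needs no additional set-theoretic hypothesis. We do not know whether its conditions imply weak compactness without assuming $V=L$.
\end{remark}

\end{document}
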